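\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\h}{\widehat{h}}
\newcommand{\e}{\varepsilon}
\newcommand{\LOG}{\textnormal{LOG}}
\newcommand{\vol}{\textnormal{vol}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\demo}{\noindent \textit{Proof}: }

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\begin{document}

\title{The Rodriguez Villegas conjecture in a fixed exterior power, and the number of points of small height in a number field}
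\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract } Rodriguez Villegas has conjectured a lower bound, independent of the field, for the $\ell^1$-norm of a nonzero element of the $j$-th exterior power of the unit lattice of a number field. The case $j=1$ is Lehmer's problem. We prove such a bound for each fixed $j\geq2$ and for all nonzero elements, decomposable or not: in a field of degree $D$ the norm is at least $c(j,\e)D^{1-\e}$. This settles the exterior square case, which Kim and Song had studied for particular families of fields, and in that case the exponent $1$ is best possible. We also prove the conjectured inequality, with absolute constants, for $j\geq2$ up to a constant times $\log D/\log\log D$. The main ingredient is a counting theorem valid for the canonical height of any rational map: for small $h$, a field of degree $D$ contains at most $h^{-C(1+Dh^2)}$ points of height at most $h$. For the Weil height, the bound of Loher and Masser has $Dh$ in the exponent. The counting theorem also gives lower bounds for regulators of subgroups of large rank, in unit groups and in Mordell--Weil groups.

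\tableofcontents

\bigskip

\noindent \textit{classification:} 11G50, 11R27, 11H60, 37P30

\medskip

\noindent \textit{keywords:} units, regulators, Lehmer's problem, canonical heights, spherical codes

\section{Introduction}

\subsection{Introduction}

\noindent Let $L$ be a number field of degree $D$ with $n$ archimedean places. For a unit $u$ of $L$ put $\LOG(u)=([L_v:\R]\log|u|_v)_{v\mid\infty}\in\R^n$. These vectors form a lattice $\E=\E_L$ of rank $r=n-1$. If $h$ denotes the absolute logarithmic Weil height, then
\begin{equation}\label{l1}
\|\LOG(u)\|_1=2D\,h(u).
\end{equation}
The standard basis of $\R^n$ gives a basis of $\ext{j}\R^n$, and hence norms $\|\cdot\|_1$ and $\|\cdot\|_2$ on this space. The subject of this article is the following question: how small can a nonzero element of $\ext{j}\E$ be as $L$ varies? For $j=1$ this is Lehmer's problem. For $j=r$ it asks for a lower bound for the regulator, which Zimmert \cite{zimmert} provided.

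\medskip

\noindent The intermediate question goes back to Bertrand \cite{bertrand}. He asked whether, for each $j\geq2$, the Euclidean norm of a nonzero decomposable element $x_1\wedge\dots\wedge x_j$ is bounded below. Amoroso and David \cite{ad99} showed that it is for $j\geq3$. Rodriguez Villegas then proposed a conjecture for the $\ell^1$-norm of arbitrary elements. Chinburg, Friedman and Sundstrom \cite{cfrs} proved it for the decomposable elements attached to certain subgroups of large rank. Further results on decomposable elements are due to Amoroso and David \cite{ad21} and to Akhtari and Vaaler \cite{av}.

\medskip

\noindent The norm of a non-decomposable element is not the covolume of a subgroup. Already for $j=2$, such an element may involve all $r$ fundamental units. Kim and Song \cite{ks1,ks2} pointed out that the earlier work concerns decomposable elements only, and they treated the whole exterior square for real multiquadratic fields and for real Galois quartic fields.

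\medskip

\noindent We treat all number fields and every fixed $j\geq2$ (Theorem \ref{rv} and Corollary \ref{rvcor}). The idea is to contract a given element against $j-1$ linear forms that are integral on $\E$ and have very small coefficients. This produces units whose height can be bounded below by the theorem of Amoroso and David. The linear forms exist because $\E$ has few short vectors. This last fact comes from a general counting theorem (Theorem \ref{count}), which seems to us of independent interest.

\subsection{Statements}

\subsubsection{Points of small height}

\noindent The following bounds are known.

\begin{theor}\label{lm}\textnormal{\textbf{(Loher--Masser \cite{lm}, Baker \cite{baker})}}
\begin{enumerate}
\item There is an absolute constant $C$ such that a number field of degree $D$ contains at most $CD(\log 3D)\,e^{2Dh}$ elements of Weil height at most $h$.
\item Let $f$ be a rational map of degree at least $2$ over a number field $K$, with canonical height $\h_f$. There are $c,C>0$ such that, if $[L:K]=D$, at most $CD\log 3D$ points of $\PP^1(L)$ satisfy $\h_f\leq c/D$.
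\end{enumerate}
\end{theor}

\noindent For elliptic curves the second statement is due to Masser \cite{masser}. Both statements give a polynomial number of points up to a height of about $1/D$. We move this threshold to $1/\sqrt D$, and beyond it we obtain an exponent that is essentially quadratic in $h$.

\begin{theo}\label{count} Let $f$ be a rational map of degree at least $2$ over a number field $K$. There are constants $h_0\in(0,\frac12]$ and $C>0$, depending only on $f$ and $K$, such that for every extension $L/K$ of degree $D$ and every $h\in(0,h_0]$,
\[\#\left\{x\in\PP^1(L)\ :\ \h_f(x)\leq h\right\}\ \leq\ h^{-C(1+Dh^2)}.\]
\end{theo}

\noindent The map $f(z)=z^2$ gives the Weil height, and Latt\`es maps give N\'eron--Tate heights. As in \cite{hs} and \cite{baker}, we start from the expression of $\h_f(x)+\h_f(y)$ as a sum of Green functions. Those papers average this identity over pairs of points. We instead regard it as an upper bound for the inner products in a spherical code, and use high moments. The argument is a variant of the linear programming method of Delsarte, Goethals and Seidel \cite{dgs} and of Kabatiansky and Levenshtein \cite{kl}, combined with the inequality of Welch \cite{welch}.

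\subsubsection{Exterior powers of the unit lattice}

\begin{conj}\label{conj}\textnormal{\textbf{(Rodriguez Villegas, see \cite{cfrs})}} There are absolute constants $c_0>0$ and $c_1>1$ such that $\|\omega\|_1\geq c_0c_1^j$ for every number field $L$, every $j\geq1$ and every nonzero $\omega\in\ext{j}\E_L$.
\end{conj}

\begin{theo}\label{rv} There are an absolute constant $C$ and, for each $\e>0$, a constant $c(\e)>0$ with the following property. For every number field $L$ of degree $D$, every $j\geq2$ and every nonzero $\omega\in\ext{j}\E_L$,
\[\|\omega\|_1\ \geq\ \frac{c(\e)\,D^{1-\e}}{\left(Cj(\log 3D)^3\right)^{j}}.\]
\end{theo}

\begin{cor}\label{rvcor} Let $L$ be a number field of degree $D$, let $j\geq2$, and let $\omega\in\ext{j}\E_L$ be nonzero.
\begin{enumerate}
\item We have $\|\omega\|_1\geq c(j,\e)D^{1-\e}$. In particular $\|\omega\|_1$ is bounded below in terms of $j$ alone.
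\item If $j\leq2+\dfrac{\log D}{5\log\log 16D}$, then $\|\omega\|_1\geq c_0\,2^j$ with an absolute constant $c_0>0$.
\end{enumerate}
\end{cor}

\noindent For $j=2$ the exponent $1$ cannot be increased (see the appendix). In the exterior square we also control the Euclidean norm of the non-decomposable elements.

\begin{theo}\label{square} If $L$ has degree $D$ and $\omega\in\ext{2}\E_L$ is not decomposable, then $\|\omega\|_2\geq c(\e)D^{1/2-\e}$ for every $\e>0$.
\end{theo}

\noindent For decomposable elements, Theorem \ref{count} gives a bound that is uniform in the rank.

\begin{theo}\label{covol} There is an absolute constant $c>0$ with the following property. Let $L$ have degree $D$, let $x_1,\dots,x_m\in\E_L$ be linearly independent with $m\geq3$, and put $\ell=\log(eD/m)$. Then
\[\|x_1\wedge\dots\wedge x_m\|_1\geq\left(\frac{cD}{m\ell}\right)^{m/2}\qquad\text{and}\qquad\|x_1\wedge\dots\wedge x_m\|_2\geq\left(\frac{c}{\ell}\right)^{m/2}.\]
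\end{theo}

\noindent An analogue for Mordell--Weil groups is given in Proposition \ref{mw}.

\medskip

\noindent \textbf{Remark 1.1.} We do not prove Conjecture \ref{conj} in full. The case $j=1$ is untouched. For non-decomposable elements we obtain the conjectured growth in $j$ only in the range of Corollary \ref{rvcor}. Bertrand's Euclidean question for decomposable elements of the exterior square also remains open.

\medskip

\noindent \textbf{Plan of the article:} Section 2 collects the known results that we use. Section 3 proves Theorem \ref{count}. Section 4 constructs the small integral linear forms and proves Theorems \ref{rv} and \ref{square}. Section 5 deals with regulators. The appendix shows that the exponent for the exterior square is optimal.

\section{Preliminaries}

\noindent The letters $c,C,C_1,C_2,\dots$ denote positive constants, and $c,C$ may change from line to line. In Sections 2.3 and 3 they depend on $f$ and $K$. Elsewhere they are absolute unless a dependence is indicated.

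\subsection{Successive minima of the unit lattice}

\begin{theor}\label{ad}\textnormal{\textbf{(Dobrowolski \cite{dob}, Amoroso--David \cite{ad99})}} For each $k\geq1$ there are $c(k)>0$ and $\kappa(k)>0$, with $\kappa(1)=3$, such that any multiplicatively independent elements $\alpha_1,\dots,\alpha_k$ of a number field of degree $D$ satisfy
\[h(\alpha_1)\cdots h(\alpha_k)\geq c(k)\,D^{-1}(\log 3D)^{-\kappa(k)}.\]
\end{theor}

\noindent Let $\lambda_1\leq\dots\leq\lambda_r$ and $\nu_1\leq\dots\leq\nu_r$ be the successive minima of $\E$ for $\|\cdot\|_1$ and $\|\cdot\|_2$ respectively. Since $\|x\|_1\leq\sqrt D\,\|x\|_2$ on $\R^n$, we have $\nu_i\geq\lambda_i/\sqrt D$. By (\ref{l1}) and Theorem \ref{ad},
\begin{equation}\label{prod}
\lambda_1\cdots\lambda_k\geq c(k)\,D^{k-1}(\log 3D)^{-\kappa(k)}\qquad(k\leq r).
\end{equation}
The geometric mean $G_m=(\lambda_1\cdots\lambda_m)^{1/m}$ is nondecreasing in $m$, and $G_m\leq\lambda_m$. Hence
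\begin{equation}\label{mean}
\lambda_m\geq G_m\geq c(k)D^{1-2/k}\quad(k\leq m\leq r),\qquad\quad \lambda_m\geq G_m\geq cD^{3/5}\quad(3\leq m\leq r).
\end{equation}

\subsection{Geometry of numbers}

\noindent The first three statements below are the classical theorems of Minkowski, van der Corput and Mahler (see \cite{cassels}). The last is due to Reisner \cite{reisner}.

\begin{theor}\label{gn} Let $F$ be a lattice in $\R^m$, of covolume $\vol(F)$. Let $B$ be a symmetric convex body with polar $B^\circ$, and let $\lambda_i(F)$ be the successive minima of $F$ with respect to $B$.
\begin{enumerate}
\item $\lambda_1(F)\cdots\lambda_m(F)\,\vol(B)\leq2^m\vol(F)$.
\item $\#(F\cap B)\geq\vol(B)/(2^m\vol(F))$.
\item There are independent linear forms $\phi_1,\dots,\phi_m$, integral on $F$, with $\sup_B|\phi_i|\leq m!/\lambda_i(F)$.
\item If $B^\circ$ is a sum of segments, then $\vol(B)\,\vol(B^\circ)\geq4^m/m!$.
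\end{enumerate}
\end{theor}

\noindent For $\phi\in\R^n$, let $\iota_\phi$ denote contraction with the linear form $\langle\phi,\cdot\rangle$. On basis elements one checks that
\begin{equation}\label{contr}
\|\iota_\phi\omega\|_1\leq j\,\|\phi\|_\infty\|\omega\|_1\qquad\left(\omega\in\ext{j}\R^n\right).
\end{equation}

\noindent \textbf{Definition 2.1.} The \textit{support} of a nonzero $\omega\in\ext{j}\E$ is the subspace $W$ of $\R\E$ spanned by all the vectors $\iota_{\phi_1}\cdots\iota_{\phi_{j-1}}\omega$.

\medskip

\noindent By standard linear algebra, $W$ is the smallest subspace with $\omega\in\ext{j}W$. Its dimension is at least $j$, with equality exactly when $\omega$ is decomposable. It is spanned by elements of $\E$. As $\E\cap W$ is a direct summand of $\E$, we have $\omega\in\ext{j}(\E\cap W)$.

\subsection{Green functions}

\noindent Let $f$ and $K$ be as in Theorem \ref{count}. For a place $v$ of $K$ put $n_v=[K_v:\Q_v]/[K:\Q]$. Let $\mu_v$ be the canonical probability measure of $f$ on the Berkovich projective line over $\C_v$, which is the Riemann sphere if $v\mid\infty$. Let $\delta_v\leq1$ be the chordal distance. At a finite place it extends to the Berkovich line as the spherical Hsia kernel, which satisfies the ultrametric inequality.

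\medskip

\noindent \textbf{Notation.} For a symmetric kernel $k$ at the place $v$, the \textit{centred} kernel is
\[k^{\circ}(x,y)=k(x,y)-\int k(x,z)\,d\mu_v(z)-\int k(z,y)\,d\mu_v(z)+\iint k\,d\mu_v\,d\mu_v .\]
It is the integral of $k$ against the product of the signed measures $[x]-\mu_v$ and $[y]-\mu_v$, where $[x]$ is the Dirac mass. The Arakelov--Green function of $f$ is $g_v=(-\log\delta_v)^{\circ}$.

\begin{theor}\label{green}\textnormal{\textbf{(Baker--Rumely \cite[Chapter 10]{br}, Favre--Rivera-Letelier \cite{frl})}} There is a finite set $S$ of places of $K$, containing the archimedean ones, with the following properties.
\begin{enumerate}
\item If $[L:K]=D$ and $x\neq y$ lie in $\PP^1(L)$, then, with $\sigma$ running over the $K$-embeddings,
\[\h_f(x)+\h_f(y)=\sum_v\frac{n_v}{D}\sum_{\sigma:L\to\C_v}g_v(\sigma x,\sigma y).\]
\item For $v\notin S$ we have $g_v=-\log\delta_v\geq0$.
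\item For $v\in S$ the measure $\mu_v$ has a H\"older continuous potential.
\end{enumerate}
\end{theor}

\noindent By Jensen's formula, the last property gives $\beta\in(0,1]$ and $C$ such that
\begin{equation}\label{mass}
\mu_v\{z:\delta_v(x,z)\leq t\}\leq Ct^\beta\qquad(v\in S,\ x\in\PP^1(\C_v),\ t>0).
\end{equation}

\section{Proof of Theorem \ref{count}}

\noindent We call a real symmetric matrix or kernel \textit{positive} if it is positive semidefinite.

\subsection{A lemma on Gram matrices}

\noindent When $b=0$, the next lemma is a standard bound for spherical codes. What matters for us is that $b$ may have any rank and that the hypothesis is one-sided.

\begin{lemme}\label{code} Let $0<\rho\leq1$ and $0<\theta\leq\rho^2/30$. Let $u_1,\dots,u_N\in\R^d$ satisfy $\rho\leq\|u_i\|_2\leq1$, and let $b=(b_{ij})$ be a positive $N\times N$ matrix with $b_{ii}\leq\Delta$. Suppose that
\[\langle u_i,u_j\rangle+b_{ij}\leq\theta\qquad\text{for all }i\neq j.\]
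Then $N\leq(1+\Delta)\,\theta^{-2l-1}$, where $l=\lceil500\,d\,\theta^2/\rho^4\rceil$.
\end{lemme}

\demo Put $a_{ij}=\langle u_i,u_j\rangle$. In this proof, operations on matrices are entrywise, and $\Av$ is the average of the $N^2$ entries. By Schur's theorem, a product of positive matrices is positive, so its average is nonnegative. In particular $\Av[a^k]\geq0$ for all $k$.

Assume that $N>(1+\Delta)\theta^{-2l-1}$. Let $T=1/(2\theta)$, and for $0\leq t\leq T$ put
\[w=(1+ta)^{2l},\qquad Z(t)=\Av\left[(1+ta)^{2l+1}\right].\]
The matrix $w$ is positive, its entries are nonnegative, and $\Av[w]\geq1$. Its diagonal entries are at most $(1+T)^{2l}\leq\theta^{-2l}$. Since $\Av[wb]\geq0$, separating the diagonal gives
\[0\leq\Av[wa]\leq\Av[w(a+b)]\leq\theta\,\Av[w]+\frac{(1+\Delta)\theta^{-2l}}{N}\leq2\theta\,\Av[w].\]
Moreover $Z(t)=\Av[w]+t\,\Av[wa]\geq\Av[w]$. Therefore
\[Z'(t)=(2l+1)\,\Av[wa]\leq2\theta(2l+1)Z(t).\]
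As $Z(0)=1$, we get $Z(T)\leq e^{2l+1}\leq e^{3l}$. Every term in the binomial expansion of $Z(T)$ is nonnegative, so
\begin{equation}\label{up}
\Av[a^{2l}]\leq T^{-2l}Z(T)\leq(4e^3\theta^2)^l.
\end{equation}

On the other hand, $a^l$ is the Gram matrix of the symmetric tensors $u_i^{\otimes l}$. Its rank is thus at most $\binom{d+l-1}{l}\leq\left(e(1+d/l)\right)^l$, and its trace is at least $N\rho^{2l}$. For a real symmetric matrix, the square of the trace is at most the rank times the sum of the squares of the entries. This gives Welch's inequality
\begin{equation}\label{down}
\Av[a^{2l}]\geq\left(\frac{\rho^4}{e(1+d/l)}\right)^l.
\end{equation}
Comparing (\ref{up}) and (\ref{down}), and using $4e^4<219$, we find
\[\rho^4\leq4e^4\left(\theta^2+\frac{d\theta^2}{l}\right)\leq219\left(\frac1{900}+\frac1{500}\right)\rho^4<\rho^4,\]
a contradiction.\hfill$\Box$

\subsection{Regularisation of the Green functions}

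\noindent For $v\mid\infty$, identify $\PP^1(\C_v)$ with the unit sphere of $\R^3$, so that $\delta_v(x,y)^2=(1-\langle x,y\rangle)/2$. Put
\[m_{v,k}=\int z^{\otimes k}\,d\mu_v(z),\qquad u_v(x)=\tfrac12(x-m_{v,1}).\]
Since $\mu_v$ is not a Dirac mass, $\|m_{v,1}\|_2<1$. So there is $\rho>0$ such that $\rho\leq\|u_v(x)\|_2\leq1$ for all $v\mid\infty$ and all $x$.

\begin{lemme}\label{reg} For $v\in S$ and $0<\eta\leq\frac12$, there is a kernel $g_{v,\eta}$ on $\PP^1(\C_v)$ such that:
\begin{enumerate}
\item $g_{v,\eta}(x,y)\leq g_v(x,y)+C\eta^\beta$ for $x\neq y$;
\item $g_{v,\eta}(x,x)\leq2\log(1/\eta)+1$;
\item if $v$ is finite, $g_{v,\eta}$ is positive, and if $v\mid\infty$, the kernel $g_{v,\eta}(x,y)-\langle u_v(x),u_v(y)\rangle$ is positive.
\end{enumerate}
\end{lemme}

\demo We take $g_{v,\eta}=k^\circ$, where
\[k=-\tfrac12\log(\delta_v^2+\eta^2)\quad\text{if }v\mid\infty,\qquad\quad k=-\log\max(\delta_v,\eta)\quad\text{otherwise}.\]
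In both cases $-\frac12\leq k\leq\log(1/\eta)$, which gives point 2.

The difference $k'=-\log\delta_v-k$ is nonnegative. By (\ref{mass}) and Fubini's theorem, the integral $\int k'(x,z)\,d\mu_v(z)$ is at most
\[C\int_0^\infty\frac{t^\beta\,\eta^2}{t(t^2+\eta^2)}\,dt\quad\text{if }v\mid\infty,\qquad\quad C\int_0^\eta t^{\beta-1}\,dt\quad\text{otherwise}.\]
Both quantities are $O(\eta^\beta)$. Hence $g_v-g_{v,\eta}=(k')^\circ\geq-C\eta^\beta$, which is point 1.

Let $v$ be finite. Then $k(x,y)=\int_\eta^1\mathbf{1}_{\delta_v(x,y)\leq t}\,dt/t$. For $0<t<1$, the ultrametric inequality gives $\mathbf{1}_{\delta_v(x,y)\leq t}=\sum_B\mathbf{1}_B(x)\mathbf{1}_B(y)$. Here $B$ runs over the closed Berkovich discs of chordal radius $t$, which are disjoint and countable in number. After centring, this kernel becomes
\[\sum_B\left(\mathbf{1}_B(x)-\mu_v(B)\right)\left(\mathbf{1}_B(y)-\mu_v(B)\right),\]
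which is positive. So $k^\circ$ is positive.

Let $v\mid\infty$, and put $q=1+2\eta^2\leq\frac32$. Then
\[k(x,y)=-\frac12\log\frac q2+\sum_{i\geq1}\frac{\langle x,y\rangle^i}{2iq^i},\qquad\text{so}\qquad k^\circ(x,y)=\sum_{i\geq1}\frac{\langle x^{\otimes i}-m_{v,i},\,y^{\otimes i}-m_{v,i}\rangle}{2iq^i}.\]
Each term of the last series is a positive kernel. The first one equals $(2/q)\langle u_v(x),u_v(y)\rangle$, and $2/q\geq1$. This proves point 3.\hfill$\Box$

\subsection{Conclusion}

\noindent Let $x_1,\dots,x_N$ be distinct points of $\PP^1(L)$ with $\h_f(x_i)\leq h$. Take $\eta=h^{1/\beta}$ and put
\[\gamma_{ij}=\sum_{v\in S}\frac{n_v}{D}\sum_{\sigma:L\to\C_v}g_{v,\eta}(\sigma x_i,\sigma x_j),\qquad u_i=\left(\sqrt{n_v/D}\;u_v(\sigma x_i)\right)_{v\mid\infty,\ \sigma}.\]
The $u_i$ lie in $\R^d$ with $d\leq3[K:\Q]D$. They satisfy $\rho\leq\|u_i\|_2\leq1$ because $\sum_{v\mid\infty}n_v=1$.

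By Lemma \ref{reg}, the matrix $b_{ij}=\gamma_{ij}-\langle u_i,u_j\rangle$ is positive, and its diagonal entries are at most $\Delta=C\log(1/h)$. By the same lemma and points 1 and 2 of Theorem \ref{green}, for $i\neq j$ we have
\[\gamma_{ij}\leq\h_f(x_i)+\h_f(x_j)+C\eta^\beta\leq\theta,\qquad\text{where }\theta=(2+C)h.\]
Choose $h_0\leq\frac12$ so that $h\leq h_0$ implies $\eta\leq\frac12$ and $\theta\leq\rho^2/30$. Lemma \ref{code} then applies, with $l\leq1+CDh^2$, and gives
\[N\leq\left(1+C\log(1/h)\right)h^{-2l-1}\leq h^{-C(1+Dh^2)}.\]
This proves Theorem \ref{count}.\hfill$\Box$

\section{Proof of Theorems \ref{rv} and \ref{square}}

\subsection{Short vectors of the unit lattice}

\begin{lemme}\label{short} For every $R\geq1$,
\[\#\left\{x\in\E\ :\ \|x\|_1\leq R\sqrt D\right\}\leq\left(2+D/R^2\right)^{C_1R^2}.\]
In particular, $\E$ has at most $(3D)^{C_1R^2}$ vectors with $\|x\|_2\leq R$.
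\end{lemme}

\demo By (\ref{l1}), these vectors come from units of height at most $h=R/(2\sqrt D)$. Let $h_0$ be the constant of Theorem \ref{count} for $f(z)=z^2$ over $\Q$. If $h\leq h_0$, that theorem gives the claim, since $1+Dh^2\leq2R^2$ and $1/h\leq2+D/R^2$. If $h>h_0$, Theorem \ref{lm} bounds the logarithm of the count by $CR\sqrt D\leq CR^2/(2h_0)$.\hfill$\Box$

\subsection{Small integral linear forms}

\noindent \textbf{Notation.} Put $\E^\sharp=\{\phi\in\R^n:\langle\phi,x\rangle\in\Z\text{ for all }x\in\E\}$.

\begin{prop}\label{dual} The linear forms $\langle\phi,\cdot\rangle$, with $\phi\in\E^\sharp$ and $\|\phi\|_\infty\leq C_2(\log 3D)^3$, span the dual space of $\R\E$.
\end{prop}

\demo We first remove a bounded number of short vectors. We then apply the Gaussian method of Banaszczyk \cite{ban} to the quotient, and finally restore the missing directions.

\medskip

\noindent \textbf{Step 1.} Let $k\geq0$ be the least integer with $\nu_{k+1}>4^{k+1}$, where $\nu_{r+1}=\infty$. Thus $\nu_i\leq4^i$ for $i\leq k$. If $k\geq3$, then (\ref{mean}) gives $cD^{1/10}\leq\nu_3\leq64$, so $D$ is bounded. Since $k<D$, the integer $k$ is bounded by an absolute constant in every case.

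Choose independent vectors of $\E$ of Euclidean lengths $\nu_1,\dots,\nu_k$, and let $F_0$ be the intersection of $\E$ with their span. Let $V$ be the orthogonal complement of $F_0$ in $\R\E$. The orthogonal projection $\Lambda$ of $\E$ to $V$ is a lattice in $V$.

Every point of $\R F_0$ lies within $\frac12(\nu_1+\dots+\nu_k)\leq4^k$ of $F_0$. So a nonzero $\bar x\in\Lambda$ has a lift $x\in\E$ with
\[4^{k+1}<\nu_{k+1}\leq\|x\|_2\leq\|\bar x\|_2+4^k.\]
It follows that $\|\bar x\|_2\geq1$ and $\|x\|_2\leq2\|\bar x\|_2$. By Lemma \ref{short}, for each integer $q\geq1$ there are at most $(3D)^{8C_1q}$ vectors of $\Lambda$ with $q\leq\|\bar x\|_2^2<q+1$. Define $s>0$ by $\pi s^2=(8C_1+1)\log 3D$. Then
\begin{equation}\label{theta}
\sum_{\bar x\in\Lambda\setminus\{0\}}e^{-\pi s^2\|\bar x\|_2^2}\leq\sum_{q\geq1}(3D)^{-q}\leq\frac12.
\end{equation}

\noindent \textbf{Step 2.} Let $\Lambda^*\subset V$ be the dual lattice. It is contained in $\E^\sharp$. Put $t=s\sqrt{\log 6n}$, so that $t\leq C\log 3D$. We claim that
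\begin{equation}\label{cover}
\text{every coset of $\Lambda^*$ in $V$ contains a vector $y$ with $\|y\|_\infty\leq t$.}
\end{equation}
For $z\in V$, the Poisson summation formula gives
\[\Theta(z):=\sum_{y\in\Lambda^*+z}e^{-\pi\|y\|_2^2/s^2}=s^{\dim V}\vol(\Lambda)\sum_{\bar x\in\Lambda}e^{-\pi s^2\|\bar x\|_2^2}\cos\left(2\pi\langle\bar x,z\rangle\right).\]
By (\ref{theta}), the ratio of any two values of $\Theta$ is at most $3$. Choose $y\in\Lambda^*+z$ at random, with probability $e^{-\pi\|y\|_2^2/s^2}/\Theta(z)$. For $w\in V$, completing the square shows that the expectation of $e^{2\pi\langle y,w\rangle/s^2}$ is
\[e^{\pi\|w\|_2^2/s^2}\,\frac{\Theta(z-w)}{\Theta(z)}\leq3\,e^{\pi\|w\|_2^2/s^2}.\]
Take for $w$ the projection to $V$ of $\pm t$ times the $i$-th standard basis vector. Then $\|w\|_2\leq t$ and $\langle y,w\rangle=\pm ty_i$. By Markov's inequality, the event $\pm y_i\geq t$ has probability at most $3e^{-\pi t^2/s^2}$. The $2n$ events of this kind have total probability at most $(6n)^{1-\pi}<1$. This proves (\ref{cover}).

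It follows that the vectors of $\Lambda^*$ of sup norm at most $3t$ span $V$. Indeed, suppose that they span a proper subspace $V'$. Choose $z\in V$ whose sup norm and whose sup distance to $V'$ both equal $2t$. If $y\in\Lambda^*+z$ is as in (\ref{cover}), then $y-z$ is a vector of $\Lambda^*$ of sup norm at most $3t$ that lies outside $V'$, a contradiction. We have thus spanned the space of linear forms vanishing on $F_0$.

\medskip

\noindent \textbf{Step 3.} By Theorem \ref{gn}, point 3, there are $k$ independent linear forms on $\R F_0$, integral on $F_0$, whose norm with respect to $\|\cdot\|_1$ is at most $k!/\lambda_1$. By (\ref{prod}) for the first minimum, $k!/\lambda_1\leq C(\log 3D)^3$.

Let $\psi$ be one of these forms. By the Hahn--Banach theorem, it is the restriction of $\langle\phi_0,\cdot\rangle$ for some $\phi_0\in\R^n$ with $\|\phi_0\|_\infty\leq C(\log 3D)^3$. Since $F_0$ is a direct summand of $\E$, it also extends to a form on $\R\E$ that is integral on $\E$. The two extensions agree on $F_0$, so the second equals $\langle\phi_0+z,\cdot\rangle$ for some $z\in V$. Choose $y\in\Lambda^*+z$ as in (\ref{cover}). Then $\phi_0+y$ lies in $\E^\sharp$, induces $\psi$ on $F_0$, and has sup norm $O((\log 3D)^3)$. These $k$ forms, together with those of Step 2, span the dual of $\R\E$.\hfill$\Box$

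\subsection{Proof of Theorem \ref{rv} and of its corollary}

\noindent Fix an integer $k\geq2$ with $2/k\leq\e$. Let $W$ be the support of $\omega$, let $m=\dim W$, and put $F=\E\cap W$.

\medskip

\noindent \textbf{First case: $m\geq k$.} Put $M=C_2(\log 3D)^3$, where we may assume $C_2\geq1$. Consider the vectors $\iota_{\phi_1}\cdots\iota_{\phi_{j-1}}\omega$ with $\phi_i\in\E^\sharp$ and $\|\phi_i\|_\infty\leq M$. They lie in $\E$. By Proposition \ref{dual} and multilinearity, they span $W$. By (\ref{contr}), each has $\ell^1$-norm at most $j!\,M^{j-1}\|\omega\|_1$. Hence, by (\ref{mean}),
\[j!\,M^{j-1}\|\omega\|_1\geq\lambda_m\geq c(k)D^{1-\e},\]
which gives the stated inequality.

\medskip

\noindent \textbf{Second case: $m<k$.} Apply Theorem \ref{gn}, point 3, to $F$ with the $\ell^1$-norm, and extend the resulting forms by the Hahn--Banach theorem. We obtain $\phi_1,\dots,\phi_m\in\R^n$, integral on $F$ and independent on $W$, with $\|\phi_i\|_\infty\leq m!/\lambda_i$. Since $\omega$ is a nonzero element of $\ext{j}F$, there are $i_1<\dots<i_j$ such that $\iota_{\phi_{i_1}}\cdots\iota_{\phi_{i_j}}\omega$ is a nonzero integer. As $2\leq j\leq m<k$, inequalities (\ref{contr}) and (\ref{prod}) give
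\[\|\omega\|_1\geq\frac{\lambda_1\cdots\lambda_j}{j!\,(m!)^j}\geq c(\e)D^{1-\e}.\]
This proves Theorem \ref{rv}.\hfill$\Box$

\medskip

\noindent Point 1 of Corollary \ref{rvcor} follows from the theorem with $\e/2$ in place of $\e$. For $j$ in the range of point 2, we have, as $D\to\infty$,
\[j\log\left(2Cj(\log 3D)^3\right)\leq j\left(4\log\log 16D+O(1)\right)\leq\left(\tfrac45+o(1)\right)\log D.\]
The theorem with $\e=\frac1{10}$ then shows that $2^{-j}\|\omega\|_1$ is bounded below by a positive absolute constant.\hfill$\Box$

\subsection{Proof of Theorem \ref{square}}

\noindent Keep the notation $W$, $F$, $m$. Now $j=2$ and $m=2q\geq4$. In a suitable orthonormal basis of $W$ we have $\omega=\sum_{i=1}^qs_i\,e_{2i-1}\wedge e_{2i}$ with all $s_i>0$.

In a basis of $F$, the coefficient of $\omega^{\wedge q}/q!$ is the Pfaffian of an integer matrix. So $\omega^{\wedge q}/q!$ is a nonzero element of $\ext{m}F$, and $s_1\cdots s_q\geq\vol(F)$. The Euclidean unit ball of $W$ contains a cube of side $2/\sqrt m$. Theorem \ref{gn}, point 1, therefore gives
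\[\vol(F)^{1/m}\geq\frac{(\nu_1\cdots\nu_m)^{1/m}}{\sqrt m}\geq\frac{G_m}{\sqrt{mD}}.\]
By the inequality of arithmetic and geometric means,
\[\|\omega\|_2^2=\sum_is_i^2\geq q\,\vol(F)^{2/q}\geq\frac{G_m^4}{2mD^2}.\]
Fix an integer $k\geq4$ with $4/k\leq\e$. If $m\geq k$, then by (\ref{mean}) and $m\leq D$ the right side is at least $c(k)D^{1-8/k}$. If $m<k$, then by $G_m\geq G_4$ and (\ref{prod}) it is at least $c(k)D(\log 3D)^{-\kappa(4)}$. In both cases $\|\omega\|_2^2\geq c(\e)D^{1-2\e}$.\hfill$\Box$

\section{Proof of Theorem \ref{covol}}

\subsection{Subgroups of units}

\noindent Put $\omega=x_1\wedge\dots\wedge x_m$. By the Cauchy--Schwarz inequality,
\[\|\omega\|_1\leq\binom nm^{1/2}\|\omega\|_2\leq(eD/m)^{m/2}\|\omega\|_2,\]
so it is enough to prove the first bound.

As in \cite{av}, consider $B=\{t\in\R^m:\|\sum_it_ix_i\|_1\leq1\}$. Its polar is the sum of the segments $[-a_v,a_v]$, where $a_v\in\R^m$ is the vector of $v$-th coordinates of the $x_i$. Thus $\vol(B^\circ)=2^m\|\omega\|_1$, and Theorem \ref{gn}, point 4, gives
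\begin{equation}\label{zon}
\vol(B)\geq\frac{2^m}{m!\,\|\omega\|_1}.
\end{equation}

Suppose first that $m\geq\ell$, and take $R=\sqrt{m/\ell}\geq1$. Then $2+D/R^2=2+\ell e^{\ell-1}\leq e^{2\ell}$. By Lemma \ref{short}, the body $R\sqrt D\,B$ contains at most $e^{2C_1m}$ points of $\Z^m$. Theorem \ref{gn}, point 2, and (\ref{zon}) now yield
\[\|\omega\|_1\geq\frac{(R\sqrt D)^m}{m!\,e^{2C_1m}}\geq\left(\frac{e^{-4C_1}D}{m\ell}\right)^{m/2}.\]

Suppose next that $3\leq m<\ell$, so that $m\leq\log(eD)$. By Theorem \ref{gn}, point 1, together with (\ref{zon}) and (\ref{mean}),
\[\|\omega\|_1\geq\frac{\lambda_1\cdots\lambda_m}{m!}\geq\left(\frac{cD^{3/5}}{\log(eD)}\right)^m\geq(c'D)^{m/2}\]
for an absolute $c'>0$. This is stronger than required.\hfill$\Box$

\subsection{Mordell--Weil groups}

\noindent The same argument applies to any elliptic curve, with or without complex multiplication.

\begin{prop}\label{mw} Let $A$ be an elliptic curve over a number field $K$. There is $c=c(A/K)>0$ with the following property. Let $[L:K]=D$, and let $P_1,\dots,P_m\in A(L)$ be linearly independent over $\Z$, with $\log(eD)\leq m\leq D$. Then, for the absolute N\'eron--Tate pairing,
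\[\det\left(\langle P_i,P_j\rangle\right)\geq\left(\frac{c}{mD\log(eD/m)}\right)^{m/2}.\]
\end{prop}

\demo In this proof constants depend on $A/K$. Let $f$ be the Latt\`es map with $x(2P)=f(x(P))$, so that $\h_f(x(P))=2\langle P,P\rangle$. Put $\ell=\log(eD/m)\leq m$ and $h=h_0\sqrt{m/(D\ell)}\leq h_0$. Then $\log(1/h)\leq C\ell$ and $1+Dh^2\leq2m/\ell$. By Theorem \ref{count}, at most $e^{Cm}$ points of $A(L)$ satisfy $\langle P,P\rangle\leq h/2$.

On the other hand, a Euclidean ball of radius $\sqrt{h/2}$ in dimension $m$ has volume at least $2^m(h/2m)^{m/2}$. By Theorem \ref{gn}, point 2, there are at least $(h/2m)^{m/2}\det(\langle P_i,P_j\rangle)^{-1/2}$ such points. Comparing the two bounds gives the result.\hfill$\Box$

\appendix
\section{Appendix}

\noindent We show that the exponent $1$ in Corollary \ref{rvcor} is optimal for $j=2$.

\begin{prop} For every large $D$ there are a field $L$ of degree $D$ and a nonzero $\omega\in\ext{2}\E_L$ with $\|\omega\|_1\leq CD$.
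\end{prop}

\demo The polynomial $X^D-X-1$ is irreducible \cite{selmer}. Let $u$ be its root in $(1,2)$, and let $L=\Q(u)$. Both $u$ and $u-1$ are units, and we have $Dh(u)\leq\log 3$ and $h(u-1)\leq h(u)+\log 2$. By (\ref{l1}), the element $\omega=\LOG(u)\wedge\LOG(u-1)$ satisfies
\[\|\omega\|_1\leq\|\LOG(u)\|_1\,\|\LOG(u-1)\|_1\leq CD.\]
It remains to check that $\omega\neq0$. At the real place given by $u$, the numbers $\log|u|$ and $\log|u-1|$ have opposite signs. For large $D$, equidistribution \cite{bilu} provides a conjugate $z$ of $u$ with $|z-i|<\frac1{10}$. Then $|z-1|>1$ and $|z|^D=|z+1|>1$, so both logarithms are positive at that place. The corresponding coordinate of $\omega$ is therefore nonzero.\hfill$\Box$

\end{document}
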